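\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=27mm]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{theorem}{Theorem}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\title{An Additive Basis Theorem for Abelian Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a finite abelian group of exponent $k\geq 2$. We prove that if
$t\geq 2^{15}k^2\ln k$, then every element of $G$ is a subset sum of the
multiset union of any $t$ generating sets of $G$. In particular, the additive
basis conjecture of Jaeger, Linial, Payan and Tarsi, recently established for
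prime moduli, holds in $\Z_k^n$ for every modulus $k$.
\end{abstract}

\section{Introduction}

The additive basis conjecture of Jaeger, Linial, Payan and Tarsi \cite{JLPT}
states that for each prime $p$ there is a constant $c(p)$, independent of $n$,
such that every vector of $\Z_p^n$ is a subset sum of the multiset union of any
$c(p)$ bases. The question makes sense for any modulus, and indeed for any
finite abelian group $G$. For a finite family $(v_i)_{i\in I}$ in $G$, with
repetitions allowed, write
$$\Sigma(I)=\Big\{\sum_{i\in J}v_i : J\subset I\Big\}.$$
The family is an {\it additive basis} of $G$ if $\Sigma(I)=G$. Let the
{\it additive basis number} $a(G)$ be the least $t$ such that the multiset union
of any $t$ generating sets of $G$ is an additive basis. Repeating a single
generator shows that $a(\Z_k)\geq k-1$, so any upper bound has to involve the
exponent of $G$. The general form of the problem is whether $a(G)$ is bounded
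in terms of the exponent alone.

Alon, Linial and Meshulam \cite{ALM} proved that $a(\Z_p^n)=O(p\log n)$ for
prime $p$ and $n \geq 2$. Nagy, Pach and Tomon \cite{NPT} showed, for $p\geq5$,
that $p$ bases suffice if the coefficients $0,1$ are replaced by a suitable set
of $O(\log p)$ residues. Yu \cite{Yu} proved that $a(\Z_3^n)\leq 4$. Very
recently Keevash \cite{Kee}, and independently Zhou (see \cite{Kee}), settled
the prime case by showing that $a(\Z_p^n)\leq 2(p-1)$. These proofs produce a
permanent that is nonzero in characteristic $p$ and then apply the
Combinatorial Nullstellensatz, a step that has no evident counterpart when two
different primes divide the exponent.

For a general group of exponent $k$, Lev, Muzychuk and Pinchasi \cite{LMP}
showed that any number $t>2k\ln\log_2|G|$ of generating sets suffices. We know
of no bound in the literature that improves on this logarithmic growth in the
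rank, even for $\Z_6^n$. Here we remove the dependence on the rank for all
groups.

\begin{theorem}\label{t:main}
If $G$ is a finite abelian group of exponent $k\geq 2$, then
$$a(G)\leq \big\lceil 2^{15}k^2\ln k\big\rceil .$$
\end{theorem}

For prime $k$ the bound of Keevash and Zhou is better, and we do not determine
the optimal dependence on $k$. Our proof is independent of theirs. It is
geometric and makes no use of the factorization of $k$.

Section~\ref{s:isolate} shows that in a group code of small rate one can pass to
a nonempty set of coordinates, and forbid one symbol in each of them, so that
only the zero word survives. Section~\ref{s:basis} converts this statement into
Theorem~\ref{t:main} by a computation in the group algebra.

\section{Isolating the Zero Word of a Group Code}\label{s:isolate}

We first fix some notation. A {\it density} on $\R^d\times\{0,1\}^j$ is a
nonnegative Borel function $f$ with integral $1$ and finite first moment, with
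respect to the product of Lebesgue measure and counting measure. Let
$b(f)\in\R^{d+j}$ be its barycenter, and let
$$S(f)=\conv\{x: f(x)>0\}\subset \R^{d+j}.$$
In finite dimension, the barycenter of a probability measure concentrated on a
set lies in the convex hull of that set. Hence $b(f)\in S(f)$. We regard $\R^d$
as a subspace of $\R^{d+j}$, and for $u\in\R^d$ we put
$$\delta(f,u)=\int|f(x+u)-f(x)|\,dx .$$
Then $\delta(f,-u)=\delta(f,u)$ and
$\delta(f,u+u')\leq\delta(f,u)+\delta(f,u')$. The Euclidean norm of $u$ is
denoted by $|u|$, and for real $y$ we write $y_{\pm}=\max(\pm y,0)$.

The first claim is not new. It is the balancing principle behind the work of
Guo, Fang and Lu \cite{GFL} on the Koml\'os conjecture, in the elementary form
given to it by Karingula and Lovett \cite{KL}. We include the argument, adapted
to densities.

\begin{claim}\label{c:signs}
Let $f$ be a density on $\R^d\times\{0,1\}^j$, and let $u_1,\ldots,u_n\in\R^d$
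satisfy $\delta(f,6u_i)\leq 2/3$ for all $i$. Then there are signs
$\sigma_i\in\{\pm1\}$ such that
$$b(f)+\sum_{i=1}^n\sigma_iu_i\in S(f).$$
\end{claim}

\begin{proof}
We use induction on $n$, for all $j$ simultaneously. The case $n=0$ was noted
above. For $n\geq1$ let $u=3u_n$, and define a function on
$\R^d\times\{0,1\}^{j+1}$ by
$$g(x,0)=\tfrac12\max\{f(x+u),f(x-u)\},\qquad
  g(x,1)=\tfrac12\min\{f(x+u),f(x-u)\}.$$
Since $g(x,0)+g(x,1)=\frac12(f(x+u)+f(x-u))$, this is a density, and its
barycenter is $(b(f),\beta)$, where
$$\beta=\int g(x,1)\,dx=\frac12-\frac14\,\delta(f,2u)\geq\frac13 .$$
For real numbers $y,z,y',z'$ we have
$$|\max(y,z)-\max(y',z')|+|\min(y,z)-\min(y',z')|\leq|y-y'|+|z-z'|,$$
and therefore $\delta(g,w)\leq\delta(f,w)$ for every $w\in\R^d$. The induction
hypothesis applies to $g$ and $u_1,\ldots,u_{n-1}$. It gives a point
$p=b(f)+\sum_{i<n}\sigma_iu_i$ and a finite convex combination
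$$(p,\beta)=\sum_l\lambda_l(x_l,\tau_l),\qquad \tau_l\in\{0,1\},\quad
g(x_l,\tau_l)>0 .$$
If $\tau_l=0$, choose a sign $\rho_l$ with $f(x_l+\rho_lu)>0$. If $\tau_l=1$,
then $f$ is positive at both points $x_l\pm u$, and these indices have total
weight $\beta$. Consequently
$$p+\theta u\in S(f)\quad\text{for all }\theta\in[\gamma-\beta,\gamma+\beta],
\qquad\text{where }\gamma=\sum_{l:\,\tau_l=0}\lambda_l\rho_l .$$
Note that $|\gamma|\leq1-\beta$. If $\gamma\geq0$, then
$\gamma-\beta\leq1-2\beta\leq\frac13\leq\gamma+\beta$, so we may take
$\theta=\frac13$ and $\sigma_n=1$. If $\gamma<0$, we similarly take
$\theta=-\frac13$ and $\sigma_n=-1$.
\end{proof}

A {\it group code} is a subgroup $C$ of $\Z_k^N$, where $k\geq2$ and $N\geq1$.
For a nonempty set $I\subset[N]$ and positive weights $s=(s_i)_{i\in I}$,
consider the closed convex cone
$$K(I,s)=\Big\{x\in\R^{I\times\Z_k}:\
\sum_{i\in I}s_i\,(x_{i,c_i}-x_{i,0})\geq0\ \text{ for all }c\in C\Big\}.$$
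If $s_ix_{i,a}$ is viewed as the cost of the symbol $a$ in position $i$, then
$K(I,s)$ consists of the costs for which the zero word is a cheapest word of
$C$. Let $e_{i,a}$ be the standard basis vectors of $\R^{I\times\Z_k}$, and let
$W_i$ be the span of $\{e_{i,a}:a\neq0\}$.

We shall apply Claim~\ref{c:signs} to the Gaussian measure conditioned on this
cone. That measure can be analyzed because $C$ acts on the costs by translating
the symbols. Symmetry under the character group was used for a related volume
estimate by Basu, Kothari, Meka and Tudose \cite{BKMT}. We need a bound in every
position rather than on average, and the weights are chosen for this purpose.

\begin{claim}\label{c:density}
Let $C\subset\Z_k^N$ be a group code, and suppose that
$\varepsilon=\sqrt{2\ln|C|/N}$ is at most $1/10$. Then there are a nonempty set
$I\subset[N]$, positive weights $s$, and a density $f$ on $\R^{I\times\Z_k}$
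that vanishes outside $K(I,s)$, such that for every $i\in I$:
\begin{enumerate}
\item[(i)] $b(f)_{i,a}-b(f)_{i,0}\leq2\varepsilon$ for all $a\neq 0$;
\item[(ii)] $\delta(f,u)\leq\sqrt2\,|u|$ for all $u\in W_i$.
\end{enumerate}
\end{claim}

\begin{proof}
Let $\xi_{i,a}$, for $i\in[N]$ and $a\in\Z_k$, be independent standard normal
variables. On the simplex $\{s\in\R^N: s_i\geq0,\ \sum_i s_i=1\}$ define the
continuous function
$$\Phi(s)=\E\,\min_{c\in C}\sum_{i=1}^Ns_i\,\xi_{i,c_i}.$$
Choose $s$ that maximizes $\Phi$, let $I$ be its support, and put
$\eta=-\Phi(s)$. The expected maximum of $M$ centered normal variables of
variance $1/N$, independent or not, is at most $\sqrt{2\ln M/N}$. Comparing $s$
with $(1/N,\ldots,1/N)$, we obtain $\eta\leq\varepsilon$.

From now on we discard the positions outside $I$. Let $D\subset\Z_k^I$ be the
projection of $C$, and write $K=K(I,s)$. Two distinct words of $D$ almost surely
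have different costs, so $\sum_{i\in I}s_i\xi_{i,c_i}$ almost surely has a
unique minimizer $c^*=c^*(\xi)$ in $D$.

Let $i,j\in I$ be distinct, and replace $s_i,s_j$ by $s_i+h,s_j-h$. The minimum
in the definition of $\Phi$ is a Lipschitz function of $h$, with the integrable
Lipschitz constant $2\max_{l,a}|\xi_{l,a}|$. Almost surely it is differentiable
at $h=0$, with derivative $\xi_{i,c_i^*}-\xi_{j,c_j^*}$. By dominated
convergence and the maximality of $s$, this derivative has expectation zero.
Thus $\E\,\xi_{i,c_i^*}$ is the same for all $i\in I$. As
$\sum_{i\in I}s_i\,\E\,\xi_{i,c_i^*}=\Phi(s)$, it follows that
\begin{equation}\label{e:equal}
\E\,\xi_{i,c_i^*}=-\eta\qquad\text{for all }i\in I.
\end{equation}

For $c\in D$ define $T_c:\R^{I\times\Z_k}\to\R^{I\times\Z_k}$ by
$(T_cx)_{i,a}=x_{i,a+c_i}$. This map permutes the coordinates, so it preserves
the standard Gaussian density $\varphi$. Since $D$ is a group, the events
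$\{c^*=c\}$ and $\{T_c\xi\in K\}$ coincide up to a null set. Summing over
$c\in D$, we see that $Z=T_{c^*}\xi$ has the density
$$f=|D|\cdot\varphi\cdot\mathbf 1_K .$$
Write $b=b(f)=\E Z$. By \eqref{e:equal}, and because
$\sum_aZ_{i,a}=\sum_a\xi_{i,a}$, we have
\begin{equation}\label{e:mean}
b_{i,0}=-\eta,\qquad \sum_{a\neq0}b_{i,a}=\eta\qquad\text{for all }i\in I.
\end{equation}

Now let $u\in W_i$ be a nonzero vector with nonnegative entries. For $a\neq0$
the variable $x_{i,a}$ has a nonnegative coefficient in each of the inequalities
that define $K$. Hence $K+hu\subset K$ for all $h\geq0$. Conditionally on the
projection of $Z$ to $u^\perp$, the variable $\langle Z,u\rangle/|u|$ is
therefore a standard normal variable conditioned to lie in $[h_0,\infty)$, for
some $-\infty\leq h_0<\infty$. In particular it stochastically dominates a
standard normal variable, and so
\begin{equation}\label{e:dom}
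\E\langle Z,u\rangle\geq0,\qquad
\E\langle Z,u\rangle_-\leq\frac{|u|}{\sqrt{2\pi}} .
\end{equation}
Taking $u=e_{i,a}$ gives $b_{i,a}\geq0$ for $a\neq0$. By \eqref{e:mean} we then
have $b_{i,a}\leq\eta$, and (i) follows.

For (ii), continue to assume that $u$ has nonnegative entries. By
\eqref{e:mean} and the nonnegativity just proved,
$\E\langle Z,u\rangle\leq\eta|u|$. Together with \eqref{e:dom} this gives
$$\E\langle Z,u\rangle_+\leq\Big(\frac1{10}+\frac1{\sqrt{2\pi}}\Big)|u|
\leq\frac{|u|}2 .$$
If $x\in K$, then $x+u\in K$ and
$f(x+u)=f(x)\exp(-\langle x,u\rangle-|u|^2/2)$. Since
$(1-e^{-y})_+\leq y_+$, we get
$$\delta(f,u)=2\int\big(f(x)-f(x+u)\big)_+\,dx
\leq2\,\E\Big(\langle Z,u\rangle+\frac{|u|^2}2\Big)_+\leq|u|+|u|^2 .$$
By subadditivity, $\delta(f,u)\leq n\,\delta(f,u/n)\leq|u|+|u|^2/n$ for every
$n$, so $\delta(f,u)\leq|u|$. Finally, an arbitrary $u\in W_i$ is a difference
$u'-u''$ of two nonnegative vectors in $W_i$ with disjoint supports. Hence
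$\delta(f,u)\leq|u'|+|u''|\leq\sqrt2\,|u|$.
\end{proof}

At the barycenter of $f$, no symbol costs much more than the symbol $0$. We
next move inside the cone to a point where, in each position, all nonzero
symbols but one are strictly cheaper than $0$.

\begin{corollary}\label{c:isolate}
Let $C\subset\Z_k^N$ be a group code with $N\geq2^{15}k^2\ln|C|$. Then there are
a nonempty set $I\subset[N]$ and symbols $z_i\in\Z_k\setminus\{0\}$, $i\in I$,
with the following property: if $c\in C$ and $c_i\neq z_i$ for all $i\in I$,
then $c_i=0$ for all $i\in I$.
\end{corollary}

\begin{proof}
Here $\varepsilon\leq1/(128k)$. Take $I,s,f$ from Claim~\ref{c:density}, and put
$K=K(I,s)$, $b=b(f)$ and $Q=K-b$. The set $Q$ is convex and contains the origin.
Since $S(f)\subset K$ and $6\sqrt2/13<2/3$, Claims~\ref{c:signs}
and~\ref{c:density}(ii) give the following statement.
\begin{quote}
$(*)$\quad If $u_i\in W_i$ and $|u_i|\leq r$ for all $i\in I$, where $r>0$, then
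$\sum_{i\in I}\sigma_iu_i\in13r\,Q$ for some signs $\sigma_i$.
\end{quote}

Let $q=2^m$ be the power of two with $k\leq q<2k$. For $l\in[q]$, let
$w_{i,l}=e_{i,l}$ if $l\leq k-1$, and let $w_{i,l}=0$ otherwise. For a nonempty
set $J\subset[q]$ write
$$w_i(J)=\frac1{|J|}\sum_{l\in J}w_{i,l}\in W_i .$$
If $J$ is split into two halves $J',J''$ of equal size, then
$$w_i(J')-w_i(J)=-\big(w_i(J'')-w_i(J)\big)
=\frac1{|J|}\Big(\sum_{l\in J'}w_{i,l}-\sum_{l\in J''}w_{i,l}\Big),$$
and this vector has norm at most $|J|^{-1/2}$.

Start with $J_i=[q]$ for all $i\in I$. Suppose that all the sets $J_i$ have size
$2^j$, where $j\geq1$, and split each into two halves. By $(*)$ we can replace
every $J_i$ by one of its halves in such a way that $\sum_{i\in I}w_i(J_i)$
changes by an element of $13\cdot2^{-j/2}Q$. After $m$ rounds each $J_i$ is a
singleton $\{l_i\}$. Since
$$13\sum_{j\geq1}2^{-j/2}=13(1+\sqrt2)<32,$$
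the total change lies in $32\,Q$. In other words,
$$y=b+\frac1{32}\sum_{i\in I}\big(w_{i,l_i}-w_i([q])\big)\in K .$$

Let $z_i=l_i$ if $l_i\leq k-1$, and let $z_i=1$ otherwise. For $i\in I$ and
$a\notin\{0,z_i\}$, Claim~\ref{c:density}(i) gives
$$y_{i,a}-y_{i,0}=b_{i,a}-b_{i,0}-\frac1{32q}\leq\frac1{64k}-\frac1{32q}<0 .$$
Suppose that $c\in C$ and $c_i\neq z_i$ for all $i\in I$. Each term of
$\sum_{i\in I}s_i(y_{i,c_i}-y_{i,0})$ is then zero if $c_i=0$ and negative if
$c_i\neq0$. The sum is nonnegative because $y\in K$. Hence $c_i=0$ for all
$i\in I$.
\end{proof}

The square in the hypothesis arises because the bias $2\varepsilon$ has to be
smaller than a gain of order $1/k$. We expect that it can be avoided.

\begin{conjecture}\label{conj}
There is an absolute constant $A$ such that the conclusion of
Corollary~\ref{c:isolate} holds whenever $N\geq A\,k\ln|C|$.
\end{conjecture}

\noindent{\bf Remark:} For the repetition code $\{(a,\ldots,a):a\in\Z_k\}$, the
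conclusion requires $N\geq k-1$. By the argument of the next section,
Conjecture~\ref{conj} would improve the bound in Theorem~\ref{t:main} to
$O(k\log k)$, which is within a logarithmic factor of the lower bound $k-1$.

\section{An Additive Basis Theorem for Abelian Groups}\label{s:basis}

We need a few standard facts about characters. Let $G$ be a finite abelian group
with $kG=0$, and let $\omega\in\CC$ be a primitive $k$-th root of unity. The
group $\Hom(G,\Z_k)$ has order $|G|$, and the characters of $G$ are the maps
$g\mapsto\omega^{\chi(g)}$ with $\chi\in\Hom(G,\Z_k)$. An element
$F=\sum_gF_gX^g$ of the group algebra $\CC[G]$ is determined by its Fourier
transform
$$\widehat F(\chi)=\sum_{g\in G}F_g\,\omega^{\chi(g)},$$
and the transform of a product is the product of the transforms. For a subgroup
$H$, the transform of $U_H=|H|^{-1}\sum_{h\in H}X^h$ equals $1$ when $\chi$
vanishes on $H$, and equals $0$ otherwise.

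The proof of the next claim annihilates characters by a product of binomials.
This device goes back to van Emde Boas and Kruyswijk \cite{EK}. For its use in
connection with additive bases see \cite{Sze,NPT}.

\begin{claim}\label{c:subgroup}
Let $G\neq0$ be a finite abelian group with $kG=0$, and let $v_1,\ldots,v_N$ be
nonzero elements of $G$, where $N\geq2^{15}k^2\ln|G|$. Then $\Sigma(I)$ is a
nonzero subgroup of $G$ for some $I\subset[N]$.
\end{claim}

\begin{proof}
The group code
$$C=\{(\chi(v_1),\ldots,\chi(v_N)):\chi\in\Hom(G,\Z_k)\}$$
has at most $|G|$ words. Take $I$ and $(z_i)_{i\in I}$ from
Corollary~\ref{c:isolate}, and let $H\neq0$ be the subgroup generated by the
$v_i$ with $i\in I$. Consider
$$F=\prod_{i\in I}\big(X^{v_i}-\omega^{z_i}\big),\qquad
\widehat F(\chi)=\prod_{i\in I}\big(\omega^{\chi(v_i)}-\omega^{z_i}\big).$$
If $\chi$ does not vanish on $H$, then by Corollary~\ref{c:isolate} we have
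$\chi(v_i)=z_i$ for some $i\in I$, so $\widehat F(\chi)=0$. If $\chi$ vanishes
on $H$, then $\widehat F(\chi)$ equals
$\kappa=\prod_{i\in I}(1-\omega^{z_i})$, which is nonzero because all the $z_i$
are nonzero. Hence $F=\kappa\,U_H$, and every $h\in H$ has a nonzero coefficient
in $F$. On the other hand, expanding the product shows that $F$ is supported on
$\Sigma(I)\subset H$. Thus $\Sigma(I)=H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $t\geq2^{15}k^2\ln k$, and let $(v_i)_{i\in E}$ be the multiset union of
generating sets $B_1,\ldots,B_t$ of $G$. Among the subgroups of the form
$\Sigma(J)$ with $J\subset E$, choose a maximal one, $H=\Sigma(J)$. Such
subgroups exist, since $\Sigma(\emptyset)=0$. Note that $v_i\in H$ for all
$i\in J$.

Assume that $H\neq G$. The group $G/H$ is annihilated by $k$, so any $m$ of its
elements generate a subgroup of order at most $k^m$. Each $B_j$ therefore has at
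least $\ln|G/H|/\ln k$ elements outside $H$, and the set
$E'=\{i\in E:v_i\notin H\}$ satisfies
$$|E'|\geq t\,\frac{\ln|G/H|}{\ln k}\geq2^{15}k^2\ln|G/H| .$$
Apply Claim~\ref{c:subgroup} to the images of $(v_i)_{i\in E'}$ in $G/H$. We
obtain $I\subset E'$ such that $\Sigma(I)+H$ is a subgroup of $G$ that properly
contains $H$. As $I$ and $J$ are disjoint, this subgroup equals
$\Sigma(I\cup J)$, contrary to the choice of $H$. Hence $H=G$, and
$\Sigma(E)=G$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ALM} N. Alon, N. Linial and R. Meshulam, Additive bases of vector
spaces over prime fields, {\it J. Combin. Theory Ser. A} {\bf 57} (1991),
203--210.

\bibitem{BKMT} A. Basu, P. K. Kothari, R. Meka and S. Tudose, Optimal
sparsifiers for abelian Cayley graphs, preprint, 2026. (Cited from memory.)

\bibitem{EK} P. van Emde Boas and D. Kruyswijk, A combinatorial problem on
finite abelian groups III, Mathematisch Centrum, Amsterdam, 1969.

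\bibitem{GFL} S. Guo, E. X. Fang and J. Lu, Vector balancing and directional
total variation, preprint, 2026. (Cited from memory.)

\bibitem{JLPT} F. Jaeger, N. Linial, C. Payan and M. Tarsi, Group connectivity
of graphs: a nonhomogeneous analogue of nowhere-zero flow properties,
{\it J. Combin. Theory Ser. B} {\bf 56} (1992), 165--182.

\bibitem{KL} S. R. Karingula and S. Lovett, An elementary proof of the Koml\'os
conjecture, preprint, 2026. (Cited from memory.)

\bibitem{Kee} P. Keevash, A proof of the Additive Basis Conjecture,
arXiv:2612.28575.

\bibitem{LMP} V. F. Lev, M. E. Muzychuk and R. Pinchasi, Additive bases in
abelian groups, {\it Int. J. Number Theory} {\bf 6} (2010), 799--809.

\bibitem{NPT} J. Nagy, P. P. Pach and I. Tomon, Additive bases, coset covers,
and non-vanishing linear maps, preprint, 2021.

\bibitem{Sze} B. Szegedy, Coverings of abelian groups and vector spaces,
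{\it J. Combin. Theory Ser. A} {\bf 114} (2007), 20--34.

\bibitem{Yu} Y. Yu, Note on the additive basis conjecture, preprint, 2025.

\end{thebibliography}

\end{document}
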